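# Finite-time measurements determine the memory kernel of the viscoelastic wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the wave equation with a space-dependent, possibly singular memory kernel in the principal part, in dimension $n\ge2$. Finite-time measurements were known to determine the jet of the kernel at $s=0$. We prove that measurements on $(0,T)$ determine the wave speed and the kernel itself on $(0,T-T_0)$, where $T_0$ depends on neither $T$ nor the kernel. We assume no analyticity, no smallness, no particular form of the singularity, and nothing about geodesics. For constant speed and $n\ge3$, the time $T_0$ is optimal on centrally symmetric convex domains.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded smooth domain. Consider

$$
\partial_t^2u-\nabla\cdot\Big(a(x)\nabla u-\int_0^t\mathfrak m(s,x)\nabla u(t-s,x)\,ds\Big)=0. \tag{1.1}
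$$

This is the equation of Grebnev and Stefanov [GS] with zero prehistory and instantaneous modulus $a=\sigma+\int_0^\infty\mathfrak m\,ds$. A *medium* is a pair $(a,\mathfrak m)$ of real functions such that:

- **(A1)** $a\in C_b^\infty(\mathbb R^n)$ and $\inf a>0$.
- **(A2)** $\mathfrak m\in L^1((0,\infty);C_b^k(\mathbb R^n))$ for every $k$.
- **(A3)** $\partial_s\mathfrak m$ is bounded above, as a distribution on $s>0$.

This includes the decreasing kernels $s^{p-1}m(s,x)$ of [GS], and smooth kernels cut off after the observation time. It also includes kernels with downward jumps, and decreasing kernels of unknown variable order $p(x)$.

For $f\in C_c^\infty((0,\infty)\times\partial\Omega)$, let $u$ solve (1.1) in $\Omega$ with boundary value $f$ and zero initial data. The Dirichlet-to-Neumann map is

$$
\Lambda^Tf=(a\,\partial_{\mathbf n}u-\mathfrak m*\partial_{\mathbf n}u)|_{(0,T)\times\partial\Omega}.
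$$

### Previous results

Grebnev and Stefanov [GS, Theorem 5.1] take $\sigma=1$ and the kernel $h^{1-p}s^{p-1}m(s,x)$, with $0<p<1$ and $m$ smooth. From wave packets observed for all small $h$, they recover $\int_0^\infty s^{p-1}m\,ds$ and the Taylor series of $m$ at $s=0$. For smooth kernels, the speed and this Taylor series were recovered by Romanov [Ro] for simple metrics. Covi, de Hoop and Salo [CHS] recovered them for simple metrics if $n=2$, and under a convex foliation condition if $n\ge3$. None of these results detects a perturbation supported away from $s=0$ that leaves $a$ unchanged.

With data for all times, one can transform to an elliptic problem at a fixed frequency and recover whole kernels; see [BDI, BDU1, Ja]. Finite-time results for memory in lower-order terms are due to Dyatlov [Dy]; see also [BDU2]. For principal-part kernels with a known time factor, see [RY, DD]. I know of no earlier finite-time result that recovers a general kernel $\mathfrak m(s,x)$ in (1.1) beyond its jet.

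### New results

Let $\operatorname{wid}\Omega$ be the least width of a slab containing $\Omega$.

**Theorem 1.** *Let $(a_j,\mathfrak m_j)$, $j=1,2$, be media that agree for $x\notin\Omega$.*

*(a) There is $T_0$, depending only on $n$, $\operatorname{diam}\Omega$ and an upper bound for $\|1/a_j\|_{C^2(\overline\Omega)}$, with the following property. If $T>T_0$ and $\Lambda_1^T=\Lambda_2^T$, then*

$$
a_1=a_2,\qquad \mathfrak m_1=\mathfrak m_2\quad\text{a.e. on }(0,T-T_0)\times\Omega .
$$

*(b) Let $n\ge3$ and $c,\epsilon>0$. There is $\eta=\eta(\Omega,c,\epsilon)>0$ such that one can take $T_0=c^{-1}\operatorname{wid}\Omega+\epsilon$ whenever $\|1/a_j-c^{-2}\|_{C^1(\overline\Omega)}<\eta$ for $j=1,2$. In particular, if $a_1=a_2=c^2$ in $\Omega$, one can take $T_0=c^{-1}\operatorname{wid}\Omega$.*

A loss of time is unavoidable.

**Proposition 2.** *Let $a_1=a_2=a$, and let $d(x)$ be the distance to $\partial\Omega$ in the metric $a^{-1}dx^2$. If $\mathfrak m_1(s,x)=\mathfrak m_2(s,x)$ whenever $s+2d(x)<T$, then $\Lambda_1^T=\Lambda_2^T$.*

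Thus $T_0\ge2\max d$. A centrally symmetric convex domain has width twice its inradius, so the last value in Theorem 1(b) is optimal for such domains.

The next theorem uses the measurements of [GS]. Let $\Omega=B(0,R_0)$. Let $\mathfrak m_j\ge0$ satisfy (A2), be nonincreasing in $s$, and vanish for $x\notin\Omega$. Fix $\lambda>0$ and $0<p<1$, and put $\sigma_j=\int_0^\infty\mathfrak m_j\,ds$ and $\varepsilon=h^{1-p}$. Let $0\not\equiv\chi\in C_c^\infty(\mathbb R^n\setminus\overline\Omega)$ be radial, and set $t_0=\operatorname{dist}(\operatorname{supp}\chi,\Omega)$.

Let $u_j^{h,\omega}$ be the finite-energy solution in $\mathbb R^n$ for the medium $(1+\varepsilon\sigma_j,\varepsilon\mathfrak m_j)$, with initial data $(2\chi e^{i\lambda x\cdot\omega/h},0)$. We say that *the data agree at $h$* if $u_1^{h,\omega}=u_2^{h,\omega}$ on $(0,T)\times\partial\Omega$ for all $\omega\in\mathbb S^{n-1}$.

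**Theorem 3.** *Let $T>t_0+2R_0$.*

*(a) If the data agree at a single $h$, then the two media have the same map $\Lambda^{T-t_0}$. Hence, if $T>t_0+T_0$, then $\sigma_1=\sigma_2$ and $\mathfrak m_1=\mathfrak m_2$ for $s<T-t_0-T_0$. For $n\ge3$ one can take $T_0\to2R_0$ as $h\to0$.*

*(b) If the data agree along a sequence $h\to0$, then $\sigma_1=\sigma_2$ and $\mathfrak m_1=\mathfrak m_2$ a.e. on $\{s<T-t_0-2(R_0-|x|)\}$.*

The hypothesis on $T$ in [GS, Theorem 5.1], applied to a ray through the origin, implies $T>t_0+2R_0$. So for radial cutoffs, Theorem 3(b) strictly strengthens that theorem. Nonradial cutoffs are not treated here. I do not claim that $T_0$ in Theorem 1 is optimal for general speeds or for $n=2$.

### Method

Finite-time data give the Laplace-transformed boundary map only up to an error $e^{-T\operatorname{Re}z}$. Complex geometrical optics (CGO) solutions with parameter $\mu$ amplify this error by $e^{C\mu}$. The main step, Proposition 8, replaces this amplification by $\mu^Ne^{T_0\operatorname{Re}z}$. It follows from a maximum principle in $z$ for a supremum over all pairs of solutions.

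The computation behind this principle is modelled on Berndtsson's curvature formula [Be]. The weights use convexification as in [KSU], Faddeev's phase $\sqrt{z^2+\mu^2}$ [Fa], and Burq's device of two weights near a critical point [Bu]. The scale $|z|^2\sim\mu$ was suggested by Tataru's unique continuation theorem [Ta].

## 2. The Laplace transform

We write $\tau=\operatorname{Re}z$ and $\Pi=\{\tau\ge\tau_0\}$, with $\tau_0\ge2$ large. A hat denotes the Laplace transform in time. A Banach-space-valued function $F$ is *tempered* if it is holomorphic near $\Pi$ and $\|F(z)\|\le C_0|z|^N$ on $\Pi$. Its *order* is

$$
\operatorname{ord}F=\sup\{s:\ \|F(\tau)\|=O(e^{-s\tau})\text{ as }\tau\to+\infty\text{ on the real axis}\}\in[0,\infty].
$$

**Lemma 4.** *Let $F$ be tempered with constants $C_0,N$, and let $0\le s<\infty$.*

*(a) If $F$ is scalar and $\operatorname{ord}F\ge s$, then $|F(z)|\le C_0|z|^Ne^{-s(\tau-\tau_0)}$ on $\Pi$.*

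*(b) Let $F$ take values in the bounded linear or bilinear forms on a Banach space. Suppose it has order at least $s$ when tested on vectors from a set with dense span. Then the bound in (a) holds in norm.*

*(c) If $F=\hat f$ with $f$ scalar and the integral absolutely convergent, then $\operatorname{ord}F=\inf\operatorname{supp}f$.*

*(d) For scalar tempered functions, $\operatorname{ord}(FG)=\operatorname{ord}F+\operatorname{ord}G$.*

*Proof.* For $s'<s$, the function $z^{-N}F(z)e^{s'(z-\tau_0)}$ has exponential type. It is bounded on the real half-axis, and bounded by $C_0$ on $\partial\Pi$. The Phragmén–Lindelöf principle, applied in the two quadrants and then in $\Pi$, bounds it by $C_0$. Letting $s'\to s$ proves (a).

For (b), apply (a) on the span and use density.

In (c), the inequality $\operatorname{ord}F\ge\inf\operatorname{supp}f$ is clear. For the reverse, apply the inversion formula to $z^{-N-2}F$ and move the contour to the right using (a).

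Finally, $z^{-N-2}F$ is always the transform of a continuous function supported in $[0,\infty)$. So (d) follows from (c) and Titchmarsh's theorem, $\inf\operatorname{supp}(f*g)=\inf\operatorname{supp}f+\inf\operatorname{supp}g$. ∎

For a medium, put $\gamma(z,x)=a(x)-\hat{\mathfrak m}(z,x)$.

**Lemma 5.** *As $\tau\to\infty$, uniformly in $\operatorname{Im}z$,*

$$
\|\hat{\mathfrak m}(z)\|_{C^k}\to0,\qquad \|z\partial_z\hat{\mathfrak m}(z)\|_\infty\to0,\qquad \inf_x\operatorname{Re}(\bar z\gamma)\to\infty .
$$

*Proof.* The first limit follows from (A2). By (A2) and (A3), $\mathfrak m$ is bounded below. Hence $f=e^{-s}(\mathfrak m+C_1)$ is nonnegative and nonincreasing in $s$ if $C_1$ is large.

An integrable function with these properties is a positive superposition of indicators $1_{(0,b)}$. For $\operatorname{Re}\zeta>0$ this gives

$$
|\zeta\hat f'(\zeta)|\le2\hat f(\operatorname{Re}\zeta),\qquad \operatorname{Im}\zeta\,\operatorname{Im}\hat f(\zeta)\le0 .
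$$

For the first inequality, use $\zeta\int_0^bse^{-\zeta s}ds=\int_0^be^{-\zeta s}ds-be^{-\zeta b}$. For the second, decompose $e^{-s\operatorname{Re}\zeta}f$ and use $y\int_0^b\sin(ys)\,ds\ge0$.

Now $\hat{\mathfrak m}(z)=\hat f(z-1)-C_1/z$, and $\hat f(\tau-1)\to0$ uniformly in $x$. This gives the second limit. It also gives $\operatorname{Re}(\bar z\gamma)\ge\tau(a-\hat f(\tau-1))-C_1$, and hence the third. ∎

For large $\tau_0$ it follows that

$$
\operatorname{Re}\Big(\bar z\int(\gamma|\nabla v|^2+z^2|v|^2)\Big)\ge\|v\|_{H^1}^2,\qquad z\in\Pi .
$$

By Lax–Milgram, $-\nabla\cdot\gamma\nabla+z^2$ has tempered solution operators, both in $\mathbb R^n$ and for the Dirichlet problem. Its Dirichlet-to-Neumann map $\Lambda(z)$ is a tempered symmetric bilinear form on $H^{1/2}(\partial\Omega)$. For solutions $v_j$ belonging to two media,

$$
\langle(\Lambda_1-\Lambda_2)v_1,v_2\rangle=\int_\Omega(\gamma_1-\gamma_2)\nabla v_1\cdot\nabla v_2. \tag{2.1}
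$$

Laplace inversion gives the solution $u\in C^\infty([0,\infty);H^1(\Omega))$ that defines $\Lambda^T$. It and its time derivatives are $O(e^{\tau_0t})$. It is unique: cutting off a solution with zero data after time $T'$ produces a source supported in $t\ge T'$, so by Lemma 4(c) that solution vanishes for $t<T'$.

**Lemma 6.** *$\Lambda_1^T=\Lambda_2^T$ if and only if $\operatorname{ord}(\Lambda_1-\Lambda_2)\ge T$.*

*Proof.* The transform of the response to $f$ is $\Lambda_j\hat f$, so Lemma 4(c) gives the "if" part. Conversely, take $f=\theta(t)g(x)$. For smooth $g,g'$, Lemma 4(c),(d) give

$$
\operatorname{ord}\langle(\Lambda_1-\Lambda_2)g,g'\rangle\ge T-\inf\operatorname{supp}\theta .
$$

Let $\inf\operatorname{supp}\theta\to0$ and apply Lemma 4(b). ∎

From now through Section 6, the media agree outside $\Omega$ and $\Lambda_1^T=\Lambda_2^T$. Put

$$
b_j=\sqrt{\gamma_j},\qquad Q_j=\frac{z^2}{\gamma_j}+\frac{\Delta b_j}{b_j},\qquad P_j=-\Delta+Q_j,\qquad q=Q_1-Q_2 .
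$$

Then $q$ is supported in $\overline\Omega$, and $P_ju=0$ if and only if $(-\nabla\cdot\gamma_j\nabla+z^2)(u/b_j)=0$. Lemma 5, together with Cauchy's estimate for $\partial_z(\Delta b_j/b_j)$, gives for every $k$

$$
|z|^{-2}\|Q_j-z^2/a_j\|_{C^k}+|z|^{-1}\|\partial_zQ_j-2z/a_j\|_\infty\to0\qquad(\tau\to\infty). \tag{2.2}
$$

Let $U$ be a small open neighbourhood of $\overline\Omega$, of diameter at most $R=\operatorname{diam}\Omega+1$. Unmarked norms are $L^2(U)$ norms. Set

$$
\mathcal N_j(z)=\{u\in L^2(U):P_j(z)u=0\}.
$$

The functions $b_1,b_2$ agree to first order on $\partial\Omega$. So for $u_j\in\mathcal N_j(z)$, Green's formula gives

$$
\int qu_1u_2=\langle(\Lambda_1-\Lambda_2)(u_1/b_1),u_2/b_2\rangle .
$$

By Lemmas 6 and 4 and Caccioppoli's inequality, there is $N\ge2$ with

$$
\Big|\int qu_1u_2\Big|\le C|z|^Ne^{-T\tau}\|u_1\|\|u_2\|,\qquad z\in\Pi. \tag{2.3}
$$

## 3. A maximum principle in the frequency

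Let $D\subset\Pi$ be bounded and open, and let $K$ be a positive function on $D$. We write $\Delta_z=4\partial_z\partial_{\bar z}$; the operators $\nabla$ and $\Delta$ act in $x$. For a real $\phi\in C^\infty(\overline D\times\overline U)$ and $P=-\Delta+Q$, put

$$
g=2\partial_z\phi,\qquad \mathcal Lv=(\partial_zQ)v+2\nabla g\cdot\nabla v+(\Delta g)v .
$$

Call $\phi$ a *$K$-weight for $P$* if, for all $z\in D$ and $v\in C_c^\infty(U)$,

$$
\Delta_z\phi\ge-K(z),\qquad \|e^\phi\mathcal Lv\|^2\le K(z)\|e^\phi Pv\|^2,\qquad \|v\|\le C_z\|Pv\|. \tag{3.1}
$$

The size of $C_z$ is irrelevant.

**Lemma 7.** *Let $\phi_j$ be a $K$-weight for $P_j$, and define*

$$
M(z)=\sup\Big\{\Big|\int q(z)u_1u_2\Big|:\ u_j\in\mathcal N_j(z),\ \|e^{-\phi_j(z)}u_j\|\le1\Big\}.
$$

*If $H\in C^2(\overline D)$ and $\Delta_zH<-6K$ in $D$, then $Me^{-H}$ attains its maximum over $\overline D$ on $\partial D$.*

*Proof.* Suppose $z_k\to z$ and $u_{j,k}\in\mathcal N_j(z_k)$ is bounded in $L^2(U)$. A subsequence converges weakly to an element of $\mathcal N_j(z)$. By Caccioppoli's inequality and Rellich's theorem, it converges strongly in $L^2(\Omega)$. Hence the supremum is attained and $M$ is upper semicontinuous.

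Suppose $Me^{-H}$ has a positive maximum at $z_0\in D$. Choose an extremal pair there, with weighted norms $1$. We extend each member $u_0$ to a holomorphic family of solutions. We drop the index $j$ and write $P=P(z_0)$.

By (3.1), the functional $e^\phi Pv\mapsto-\int u_0\mathcal Lv$ is well defined and has norm at most $K^{1/2}$. So there is $\tilde u$ with

$$
\|e^{-\phi}\tilde u\|^2\le K,\qquad \int\tilde u\,Pv=-\int u_0\mathcal Lv\quad(v\in C_c^\infty(U)).
$$

We have $gPv=P(gv)+2\nabla g\cdot\nabla v+(\Delta g)v$ and $\int u_0P(gv)=0$. Therefore $u'=gu_0+\tilde u$ satisfies $Pu'+(\partial_zQ)u_0=0$.

By duality, the last inequality in (3.1) gives a bounded right inverse $G$ of $P$ on $L^2(U)$. For $z$ near $z_0$, define

$$
u(z)=\big(I+G(Q(z)-Q(z_0))\big)^{-1}\Big[u_0+(z-z_0)\big(u'+G(\partial_zQ(z_0)u_0)\big)\Big].
$$

The bracket is annihilated by $P$, so $u(z)\in\mathcal N(z)$. The family is holomorphic, with $u(z_0)=u_0$ and $\partial_zu(z_0)=u'$.

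Let $J(z)=\|e^{-\phi(z)}u(z)\|^2$. At $z_0$ we have $J=1$ and

$$
\partial_z\partial_{\bar z}J=\int e^{-2\phi}\big(|u'-gu_0|^2-\tfrac12(\Delta_z\phi)|u_0|^2\big)\le\tfrac32K .
$$

Thus $\Delta_z\log J^{1/2}\le2\partial_z\partial_{\bar z}J\le3K$ at $z_0$.

Now consider

$$
\log\Big|\int q(z)u_1(z)u_2(z)\Big|-\log J_1^{1/2}-\log J_2^{1/2}-H .
$$

It is at most $\log M-H$, with equality at $z_0$, so it has a local maximum there. Its first term is harmonic near $z_0$. Its Laplacian at $z_0$ is therefore at least $-6K-\Delta_zH>0$, a contradiction. ∎

The next two sections use this lemma to prove the main estimate.

**Proposition 8.** *If $n\ge3$, let $\varphi=x\cdot\omega$ with $|\omega|=1$. If $n=2$, let $\varphi=x_1^2-x_2^2$, with the origin at any point of $\Omega$. There is $T_0$, depending only on the quantities in Theorem 1(a), such that*

$$
\Big|\int q(\tau)u_1u_2\Big|\le C\mu^Ne^{-(T-T_0)\tau}\|e^{-\mu\varphi}u_1\|\,\|e^{\mu\varphi}u_2\| \tag{3.2}
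$$

*for all large real $\tau$, all $\mu\ge\tau^3$ and all $u_j\in\mathcal N_j(\tau)$. In the situation of Theorem 1(b), (3.2) holds with $T_0=c^{-1}\operatorname{wid}\Omega+\epsilon$ for a nonempty open set of directions $\omega$.*

## 4. Proof of Proposition 8 for $n\ge3$

Take $\omega=e_1$ and $0\in\Omega$. Let $L\le R$ be an upper bound for the width of $U$ in this direction. Let

$$
\eta>\max_j\big(\|1/a_j-1\|_{L^\infty(\Omega)}+\|\nabla(1/a_j)\|_{L^\infty(\Omega)}\big).
$$

For now $\eta$ need not be small. Write $Q=z^2+W$ for either potential. By (2.2), for small $U$ and large $\tau_0$,

$$
|W|+|\nabla W|\le\eta|z|^2,\qquad|\partial_zW|\le2\eta|z|\qquad\text{on }\Pi\times U .
$$

Choose $\delta$ and $r$ with

$$
0<\delta\le\tfrac12,\qquad 0<r\le1/\delta,\qquad4\eta Rr^2\le\delta^2. \tag{4.1}
$$

For $\mu\ge\max(1,1/\eta)$ define

$$
\alpha=\sqrt{z^2+\mu^2},\qquad\beta=\operatorname{Re}\alpha>0,\qquad\kappa=\frac{2\eta|z|^2}{\delta\mu},
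$$

$$
D=\{\tau>\tau_0,\ |z|<r\mu,\ \beta>\delta\mu\},\qquad\phi_{1,2}=\pm\beta x_1+\tfrac12\kappa|x|^2 .
$$

Constants $C_\delta$ depend only on $\delta,n,R$. By (4.1), $\kappa R\le\delta\mu/2$. Hence

$$
\tfrac12\delta\mu\le|\nabla\phi_j|\le C_\delta\mu,\qquad|\nabla Q|\le\kappa|\nabla\phi_j|. \tag{4.2}
$$

We check (3.1) for $\phi=\phi_1$. The case of $\phi_2$ follows by reflection.

**Carleman estimate.** With $f=e^\phi v$ we have $e^\phi Pv=(\mathcal A+\mathcal B)f$, where

$$
\mathcal A=-\Delta-|\nabla\phi|^2+\operatorname{Re}Q,\qquad \mathcal B=2\nabla\phi\cdot\nabla+\Delta\phi+i\operatorname{Im}Q .
$$

These operators are symmetric and antisymmetric, respectively. Since $\nabla^2\phi=\kappa I$,

$$
([\mathcal A,\mathcal B]f,f)\ge4\kappa\int(|\nabla f|^2+|\nabla\phi|^2|f|^2)-2\int|\nabla Q||f|(|\nabla\phi||f|+|\nabla f|).
$$

Using (4.2), we obtain

$$
\|e^\phi Pv\|^2\ge\|\mathcal Bf\|^2+\kappa\big(\|\nabla f\|^2+\tfrac14\delta^2\mu^2\|f\|^2\big). \tag{4.3}
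$$

**The weight conditions.** We have $\Delta_z\phi\ge0$ and $g=\alpha'x_1+\kappa_z|x|^2$, where $\kappa_z=\partial_z\kappa$. The identities $\alpha\alpha'=z$ and $\operatorname{Im}z^2=2\beta\operatorname{Im}\alpha$ give

$$
\begin{aligned}
e^\phi\mathcal Lv&=2\alpha'(\partial_1+i\operatorname{Im}\alpha)f+(\partial_zW-2\alpha'\kappa x_1+2n\kappa_z)f+4\kappa_z\,x\cdot(\nabla f-f\nabla\phi),\\
\mathcal Bf&=2\beta(\partial_1+i\operatorname{Im}\alpha)f+2\kappa\,x\cdot\nabla f+(n\kappa+i\operatorname{Im}W)f .
\end{aligned}
$$

On $D$ we have $|\alpha'|\le\delta^{-2}$ and

$$
\kappa+\mu|\kappa_z|+|W|/\mu+|\partial_zW|\le C_\delta\eta|z| .
$$

Eliminating $(\partial_1+i\operatorname{Im}\alpha)f$ between the two identities yields

$$
\|e^\phi\mathcal Lv\|\le\frac{C_\delta}\mu\Big(\|\mathcal Bf\|+\eta|z|(\|\nabla f\|+\mu\|f\|)\Big).
$$

By (4.3), the square of the right side is at most $C_\delta(\mu^{-2}+\eta/\mu)\|e^\phi Pv\|^2$. So $\phi_1,\phi_2$ are $K$-weights with $K=C_\delta\eta/\mu$.

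**The barrier.** The identity $\phi_1+\phi_2=\kappa|x|^2$ and the estimate (2.3) give, respectively,

$$
M\le C\mu^2e^{\kappa R^2},\qquad M\le C\mu^Ne^{-T\tau+L\beta+\kappa R^2}\qquad\text{on }\overline D. \tag{4.4}
$$

Let $H_0=3r\tau+((\operatorname{Im}z)^2-2\tau^2)/\mu$. Then $\Delta_zH_0=-2/\mu$, and $H_0\ge|z|^2/\mu$ on $\overline D$. Put

$$
H=-(T-L)\tau+AH_0,\qquad A=L(r^{-3}+2\delta)+C_\delta'\eta .
$$

Choose $C_\delta'$ so large that $\Delta_zH<-6K$ and $\kappa R^2\le C_\delta'\eta|z|^2/\mu$. Then $Me^{-H}\le C\mu^N$ on each of the three parts of $\partial D$:

- On $\tau=\tau_0$, use the first bound in (4.4).
- On $|z|=r\mu$, use the second. Since $\alpha$ and $z$ lie in the same quadrant, $\beta-\tau\le\mu^2/|\alpha+z|\le\mu^2/|z|=r^{-3}|z|^2/\mu$.
- On $\beta=\delta\mu$, use the second again. Here $\mu^2-|z|^2\le\operatorname{Re}\alpha^2\le\delta^2\mu^2$, so $\beta-\tau\le\delta\mu\le2\delta|z|^2/\mu$.

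Lemma 7 extends this bound to $D$.

Now let $z=\tau$ be large and real, with $\mu\ge\tau^3$. Then $\tau\in D$, $H_0(\tau)\le3r\tau$, and $\phi_{1,2}=\pm\mu x_1+O(1)$. This proves (3.2) with

$$
T_0=L+3L(r^{-2}+2r\delta)+3rC_\delta'\eta .
$$

For the general statement take $L=R$, $\delta=\frac12$ and $r=\min(1,(16\eta R)^{-1/2})$.

For the sharp statement, rescale time so that $c=1$. If $U$ is small, one value $L<\operatorname{wid}\Omega+\epsilon/3$ serves for an open set of directions. Take $r\ge2$ with $9Lr^{-2}<\epsilon/3$, and put $\delta=r^{-3}$. Finally take $\eta$ so small that (4.1) holds and $3rC_\delta'\eta<\epsilon/3$. ∎

## 5. Proof of Proposition 8 for $n=2$

In Steps 1–4, constants depend only on $R$ and the bound for $\|1/a_j\|_{C^2(\overline\Omega)}$. By (2.2), for small $U$ and large $\tau_0$, either potential satisfies

$$
\|Q\|_{C^2(\overline U)}\le C|z|^2,\qquad\|\partial_zQ\|_{L^\infty(U)}\le C|z| .
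$$

**Step 1: the weights.** We will fix absolute constants $\epsilon_0>0$ and $\Gamma\ge1$, and then a large $B\ge1$. Until $B$ is fixed, constants do not depend on it. For $\mu\ge\Gamma$, let $D=\{\tau>\tau_0,\ |z|<\mu/B\}$ and

$$
\ell=\frac{B|z|}\mu,\qquad\varrho=\Big(|x|^2+\ell^2+\frac\Gamma\mu\Big)^{1/2},\qquad\kappa=\mu\Big(\frac\ell\varrho\Big)^{3/2}.
$$

Since $\ell\le1$ and $\ell\le\varrho\le C$,

$$
|z|^2/(C\mu)\le\kappa\le\mu,\qquad\kappa\mu^2\varrho^2\ge B^2\mu|z|^2,\qquad\mu\varrho^2\ge\Gamma. \tag{5.1}
$$

Define

$$
\psi_0=\kappa\varrho^2,\qquad\psi_1=\epsilon_0\kappa\varrho x_1,\qquad\phi^\pm=\mu\varphi+\psi_0\pm\psi_1,\qquad\phi=\mu\varphi+\psi_0+\sqrt{1+\psi_1^2}.
$$

Then $\phi\ge\phi^\pm$ everywhere, and $\phi\le\phi^\pm+1$ where $\pm x_1\ge0$.

Direct differentiation gives

$$
\nabla\psi_0=\tfrac12\kappa x,\qquad \partial_j\partial_k\psi_0=\tfrac12\kappa\big(\delta_{jk}-\tfrac32x_jx_k/\varrho^2\big),\qquad|\nabla^2\psi_1|\le C\epsilon_0\kappa .
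$$

Fix $\epsilon_0$ so small that

$$
\Delta\phi^\pm\ge\kappa/8,\qquad\partial_1^2\phi^\pm\ge\mu,\qquad|\nabla\phi^\pm|+|\nabla^2\phi^\pm|\le C\mu. \tag{5.2}
$$

Where $\pm x_1\ge0$, we also have

$$
\pm\partial_1\phi^\pm\ge2\mu|x_1|+\tfrac12\epsilon_0\kappa\varrho,\qquad|\partial_2\phi^\pm|\ge\mu|x_2| .
$$

If $\ell^2\ge\varrho^2/2$, then $\kappa\ge\mu/2$. Otherwise $|x|^2+\Gamma/\mu\ge\varrho^2/2$. In both cases,

$$
\mu^2\varrho^2\le C_\Gamma(|\nabla\phi^\pm|^2+\mu)\qquad\text{where }\pm x_1\ge0. \tag{5.3}
$$

**Step 2: a gradient estimate.** Let $\Phi$ be $\phi^+$ or $\phi^-$, and let $f=e^\Phi v$. Write $\partial,\bar\partial$ for the complex derivatives in $w=x_1+ix_2$, and set

$$
X=2(\partial-\partial\Phi),\qquad Y=2(\bar\partial-\bar\partial\Phi).
$$

Then $XY=YX=e^\Phi\Delta e^{-\Phi}$ and

$$
[X^*,X]=[Y^*,Y]=2\Delta\Phi\ge0,\qquad[X^*,Y]=8\bar\partial^2\Phi .
$$

Consequently,

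$$
\|XYf\|^2=\|X^*Yf\|^2+2\int\Delta\Phi\,|Yf|^2,\qquad\|Y^*X^*f\|\le\|YX^*f\|\le\|X^*Yf\|+C\mu\|f\| .
$$

Moreover,

$$
Y^*X^*(Qf)=QY^*X^*f+2\nabla Q\cdot(\nabla f+f\nabla\Phi)+f\Delta Q .
$$

It follows that

$$
|(XYf,Qf)|\le\|Qf\|\|X^*Yf\|+\mathcal E,\qquad\mathcal E=C|z|^2\int e^{2\Phi}(|v||\nabla v|+\mu|v|^2).
$$

Expand $\|e^\Phi Pv\|^2=\|XYf-Qf\|^2$ and discard the square $(\|X^*Yf\|-\|Qf\|)^2$. This gives

$$
2\int\Delta\Phi\,|Yf|^2\le\|e^\Phi Pv\|^2+2\mathcal E .
$$

The same holds with $X$ in place of $Y$, and $|Xf|^2+|Yf|^2=2e^{2\Phi}|\nabla v|^2$. By (5.1), $|z|^4/\kappa\le C\mu|z|^2$. So (5.2) and Cauchy's inequality yield

$$
\int\kappa e^{2\Phi}|\nabla v|^2\le C\|e^\Phi Pv\|^2+C\mu|z|^2\|e^\Phi v\|^2. \tag{5.4}
$$

**Step 3: the Carleman estimate.** For real $\Theta$, integration by parts gives

$$
\int e^{2\Theta}|\partial_jv|^2\ge\int e^{2\Theta}\big((\partial_j\Theta)^2+\partial_j^2\Theta\big)|v|^2 .
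$$

Take $\Theta=\Phi+\frac12\log\kappa$. By (5.1),

$$
|\nabla\log\kappa|^2+|\nabla^2\log\kappa|\le C\varrho^{-2}\le C\mu/\Gamma,
$$

with an absolute constant. Add twice the inequality for $j=1$ to the one for $j=2$, and use (5.2). Fixing $\Gamma$ large, we get

$$
\int\kappa e^{2\Phi}(|\nabla\Phi|^2+\mu)|v|^2\le4\int\kappa e^{2\Phi}|\nabla v|^2 .
$$

Combine this with (5.4) for $\Phi=\phi^\pm$. Restrict the left side to $\pm x_1\ge0$, apply (5.3), and add the two results:

$$
\int\kappa e^{2\phi}(|\nabla v|^2+\mu^2\varrho^2|v|^2)\le C\|e^\phi Pv\|^2+C\mu|z|^2\|e^\phi v\|^2 .
$$

By (5.1), we can fix $B$ so large that the last term is absorbed. Thus

$$
\int\kappa e^{2\phi}(|\nabla v|^2+\mu^2\varrho^2|v|^2)\le C\|e^\phi Pv\|^2. \tag{5.5}
$$

**Step 4: the weight conditions.** The weight depends on $z$ only through $\ell$. With $\mathcal D=\ell\partial_\ell$, we therefore have $g=z^{-1}\mathcal D\phi$ and $\Delta_z\phi=|z|^{-2}\mathcal D^2\phi$. Explicitly,

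$$
\mathcal D\phi=\Big(\frac32+\frac{\ell^2}{2\varrho^2}\Big)\psi_0+\Big(\frac32-\frac{\ell^2}{2\varrho^2}\Big)F(\psi_1),\qquad F(y)=\frac{y^2}{\sqrt{1+y^2}} .
$$

Here $|F(y)|\le|y|$, and $F'$ and $F''$ are bounded. For $k\le2$,

$$
|\nabla^k\psi_0|+|\nabla^k\psi_1|\le C\kappa\varrho^{2-k},\qquad|\nabla^k(\ell^2/\varrho^2)|\le C\varrho^{-k}.
$$

Hence

$$
|\mathcal D^2\phi|\le C\kappa\varrho^2,\qquad|\nabla\mathcal D\phi|\le C\kappa\varrho,\qquad|\Delta\mathcal D\phi|\le C(\kappa+\kappa^2\varrho^2)\le C\kappa\mu\varrho^2 .
$$

By (5.1), also $|z\partial_zQ|\le C\kappa\mu\varrho^2$. Therefore

$$
|\mathcal Lv|\le C\frac{\kappa\varrho}{|z|}(|\nabla v|+\mu\varrho|v|).
$$

Since $\kappa\varrho^2\le C|z|^{3/2}\mu^{-1/2}$, (5.5) shows that $\phi$ is a $K$-weight with $K=C(\mu|z|)^{-1/2}$.

Let $\phi_1=\phi$, and obtain $\phi_2$ by interchanging $x_1$ and $x_2$. Both are $K$-weights, and

$$
0\le\phi_{1,2}\mp\mu\varphi\le1+C|z|^{3/2}\mu^{-1/2}. \tag{5.6}
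$$

**Step 5: the barrier.** By (5.6) and (2.3),

$$
M\le C\mu^2\exp(C_1|z|^{3/2}\mu^{-1/2}),\qquad M\le C\mu^N\exp(-T\tau+C_1\mu).
$$

Here $C_1$ has the same dependence as the constants above, while the prefactors $C$ may depend on the media and on $T$. Let

$$
H_0=6\tau-\mu^{-1/2}\big(|z|^{3/2}+4\operatorname{Re}z^{3/2}\big).
$$

Then $\Delta_zH_0=-\frac94(\mu|z|)^{-1/2}$. For $|\theta|\le\pi/2$ we have $6\cos\theta-4\cos(3\theta/2)\ge2$. Since $|z|\le\mu$, this gives $H_0\ge|z|^{3/2}\mu^{-1/2}$ on $\overline D$.

Put $H=-T\tau+AH_0$, with $A\ge C_1B^{3/2}$ so large that $\Delta_zH<-6K$. Use the first bound for $M$ on $\tau=\tau_0$ and the second on $|z|=\mu/B$. They give $Me^{-H}\le C\mu^N$ on $\partial D$, and Lemma 7 extends this to $D$.

For large real $z=\tau$ with $\mu\ge\tau^3$, we have $\tau\in D$, $H_0(\tau)\le6\tau$ and $\phi_{1,2}=\pm\mu\varphi+O(1)$. This proves (3.2) with $T_0=6A$. ∎

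## 6. Proof of Theorem 1

Let $s_0$ be the order of $q$ as an $L^\infty$-valued function. By (2.2), $\|q(\tau)\|_{C^k}=O(\tau^2)$ for every $k$. By interpolation, $q$ also has order $s_0$ in $C^4$.

We claim that $s_0\ge T-T_0$. Suppose not, and set

$$
\vartheta=\frac{T-T_0-s_0}{N+2}>0,\qquad\mu=e^{\vartheta\tau},
$$

with $\tau$ large and real.

**The case $n\ge3$.** We use the following theorem of Sylvester and Uhlmann [SU]. If $V\in L^\infty(U)$, $\zeta\in\mathbb C^n$, $\zeta\cdot\zeta=0$ and $|\zeta|\ge C_U(1+\|V\|_\infty)$, then $(-\Delta+V)u=0$ has a solution $e^{\zeta\cdot x}(1+r)$ with $\|r\|\le C_U\|V\|_\infty/|\zeta|$.

Fix a direction $\omega$ for which (3.2) holds, and fix $\xi\perp\omega$. Let $\omega'$ be a unit vector orthogonal to both. Apply the theorem to $Q_1(\tau)$ and $Q_2(\tau)$ with

$$
\zeta_{1,2}=\pm\mu\omega+i\Big(\tfrac12\xi\pm\sqrt{\mu^2-|\xi|^2/4}\;\omega'\Big).
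$$

Then (3.2) gives

$$
\Big|\int q(\tau,x)e^{ix\cdot\xi}dx\Big|\le C\mu^Ne^{-(T-T_0)\tau}+C\tau^2\mu^{-1}\|q(\tau)\|_\infty .
$$

So this integral has order at least $s_0+\vartheta$. The admissible $\xi$ contain an open set. By analyticity of Fourier transforms, the corresponding exponentials span a dense subspace of $L^1(\Omega)$. Lemma 4(b) now gives $\operatorname{ord}q\ge s_0+\vartheta$, a contradiction.

**The case $n=2$.** We construct Bukhgeim's solutions [Bk], keeping track of the size of the potentials. Put the origin at an arbitrary point of $\Omega$, and take a disc $\mathbb D\supset\overline U$. The Cauchy transforms $\partial^{-1}$ and $\bar\partial^{-1}$ on $\mathbb D$ are bounded from $L^{4/3}$ to $L^4$ and from $L^4$ to $W^{1,4}$.

Let $E=e^{\mu(w^2-\bar w^2)}=e^{4i\mu x_1x_2}$ and $\rho=(|w|^2+1/\mu)^{1/2}$. For compactly supported $F\in W^{1,4}(\mathbb D)$,

$$
2\mu EF=\partial(E\bar w\rho^{-2}F)+E\big(2\rho^{-2}F-\partial(\bar w\rho^{-2}F)\big).
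$$

There is a similar identity with $\bar\partial$. On $\mathbb D$ we have $W^{1,4}\subset L^\infty$ and

$$
\|\rho^{-1}\|_{L^2}+\|\rho^{-1}\|_{L^4}+\|\rho^{-2}\|_{L^{4/3}}\le C\mu^{1/4}.
$$

Hence

$$
\|\partial^{-1}(EF)\|_{L^4}+\|\bar\partial^{-1}(EF)\|_{L^4}+\Big|\int EF\Big|\le C\mu^{-3/4}\|F\|_{W^{1,4}}. \tag{6.1}
$$

Take $\chi_0\in C_c^\infty(\mathbb D)$ equal to $1$ on $U$, and consider

$$
f_1=1+\tfrac14\bar\partial^{-1}\big(\bar E\,\partial^{-1}(E\chi_0Q_1f_1)\big),\qquad f_2=1+\tfrac14\partial^{-1}\big(\bar E\,\bar\partial^{-1}(E\chi_0Q_2f_2)\big).
$$

By (6.1), Neumann series solve these equations with $\|f_j-1\|_{W^{1,4}}\le C\tau^2\mu^{-3/4}$. Differentiation shows that

$$
u_1=e^{\mu w^2}f_1\in\mathcal N_1(\tau),\qquad u_2=e^{-\mu\bar w^2}f_2\in\mathcal N_2(\tau).
$$

Stationary phase gives

$$
\Big|q(\tau,0)-\frac{2\mu}\pi\int Eq\Big|\le C\mu^{-1}\|q(\tau)\|_{C^4}.
$$

Since $W^{1,4}$ is an algebra, we can apply (6.1) to $F=q(f_1f_2-1)$. Together with (3.2), this gives

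$$
|q(\tau,0)|\le C\mu^{N+1}e^{-(T-T_0)\tau}+C\tau^2\mu^{-1/2}\|q(\tau)\|_{C^4}.
$$

Thus $\operatorname{ord}q(\cdot,x)\ge s_0+\vartheta/2$ for every $x\in\Omega$. Lemma 4(a) makes the bound uniform in $x$, which is again a contradiction. The claim is proved.

**From $q$ to the coefficients.** For large real $\tau$, the function $y=b_1/b_2$ is positive and equals $1$ outside $\Omega$. Since $\Delta b_j=Q_jb_j-\tau^2/b_j$,

$$
\nabla\cdot(b_2^2\nabla y)-\tau^2(y-y^{-1})=b_1b_2\,q .
$$

Evaluating at a maximum and at a minimum of $y$ gives $\tau^2\|y-y^{-1}\|_\infty\le C\|q(\tau)\|_\infty$. Therefore

$$
\operatorname{ord}(\gamma_1-\gamma_2)\ge T-T_0>0 .
$$

Letting $\tau\to\infty$ yields $a_1=a_2$. Lemma 4(c) then yields $\mathfrak m_1=\mathfrak m_2$ for $s<T-T_0$. The last assertion of part (b) follows by letting $\epsilon\to0$. ∎

## 7. Proofs of Proposition 2 and Theorem 3

**Proof of Proposition 2.** Let $z=\tau$ be real. Let $v$ solve $(-\nabla\cdot\gamma_j\nabla+\tau^2)v=0$ with a fixed real boundary value $g$.

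Fix $0<\theta<\theta'<1$. For large $\tau$ we have $\gamma_j|\theta\nabla d|^2\le\theta'^2$. Testing the equation with $e^{2\tau\theta d}v$ gives the Agmon estimate

$$
(1-\theta')\int_\Omega e^{2\tau\theta d}\gamma_j|\nabla v|^2\le\langle\Lambda_j(\tau)g,g\rangle .
$$

The right side grows at most polynomially in $\tau$.

By hypothesis, $|\gamma_1-\gamma_2|\le Ce^{-\tau(T-2d(x))}$. So (2.1) shows that

$$
\operatorname{ord}\langle(\Lambda_1-\Lambda_2)g,g'\rangle\ge T-2(1-\theta)\max d .
$$

Let $\theta\to1$ and apply Lemmas 4(b) and 6. ∎

**Proof of Theorem 3(a).** Let $\mathcal R_j=(-\nabla\cdot\gamma_j\nabla+z^2)^{-1}$ on $\mathbb R^n$, and let $\mathcal R_0=(-\Delta+z^2)^{-1}$. The solution with initial data $(F,0)$ exists for all times and has nonincreasing energy [GS, Section 7]. Its Laplace transform is $z\mathcal R_jF$. Since

$$
\mathcal R_j-\mathcal R_0=\mathcal R_j\nabla\cdot(\gamma_j-1)\nabla\mathcal R_0,
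$$

the difference $(\mathcal R_1-\mathcal R_2)F$ depends only on $\mathcal R_0F|_\Omega$, and does so linearly.

Let $Y$ be a spherical harmonic of degree $l$, and put $\nu=l+n/2-1$ and $r=|x|$. Integrating the initial data against $Y(\omega)$ gives a nonzero multiple of

$$
F=\chi(r)\,r^{1-n/2}J_\nu(\lambda r/h)\,Y(x/r).
$$

Hence $(\mathcal R_1-\mathcal R_2)F|_{\partial\Omega}$ has order at least $T$.

Let $dS$ be surface measure on $\partial\Omega$. Separation of variables gives, for $r<R_0$,

$$
\mathcal R_0F=k(z)\,r^{1-n/2}I_\nu(zr)Y,\qquad\mathcal R_0(Y\,dS)=R_0^{n/2}K_\nu(zR_0)\,r^{1-n/2}I_\nu(zr)Y,
$$

where

$$
k(z)=\int_0^\infty K_\nu(zr)F_0(r)\,dr,\qquad F_0(r)=r\chi(r)J_\nu(\lambda r/h).
$$

Define $\mathcal S_jg=\mathcal R_j(g\,dS)|_{\partial\Omega}$. It follows that

$$
k(z)(\mathcal S_1-\mathcal S_2)Y=R_0^{n/2}K_\nu(zR_0)(\mathcal R_1-\mathcal R_2)F|_{\partial\Omega}. \tag{7.1}
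$$

The right side has order at least $R_0+T$.

To compute the order of $k$, use

$$
K_\nu(\zeta)=\int_1^\infty e^{-\zeta y}k_\nu(y)\,dy,\qquad k_\nu(y)=\frac{\cosh(\nu\operatorname{arcosh}y)}{\sqrt{y^2-1}}>0 .
$$

Thus $k$ is the Laplace transform of $t\mapsto\int_1^\infty F_0(t/y)k_\nu(y)\,dy/y$, which is a convolution in the variable $\log t$. The zeros of $J_\nu$ are isolated, so $\inf\operatorname{supp}F_0=R_0+t_0$. Titchmarsh's theorem and Lemma 4(c) give $\operatorname{ord}k=R_0+t_0$.

By (7.1) and Lemma 4(d),(b), we get $\operatorname{ord}(\mathcal S_1-\mathcal S_2)\ge T-t_0$, as bilinear forms on $H^{-1/2}(\partial\Omega)$. The jump relation gives $\mathcal S_j^{-1}=\Lambda_j+\Lambda_e$, where $\Lambda_e$ is the free exterior Dirichlet-to-Neumann map. These operators are tempered. Therefore

$$
\Lambda_1-\Lambda_2=\mathcal S_1^{-1}(\mathcal S_2-\mathcal S_1)\mathcal S_2^{-1}
$$

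has order at least $T-t_0$. Lemma 6 and Theorem 1 complete the proof. ∎

**Proof of Theorem 3(b).** Put $T'=T-t_0$ and

$$
\dot\gamma=\sigma_1-\sigma_2-\hat{\mathfrak m}_1+\hat{\mathfrak m}_2,
$$

so that $\gamma_1-\gamma_2=\varepsilon\dot\gamma$. By (2.1), $\varepsilon^{-1}(\Lambda_1-\Lambda_2)$ is tempered on a fixed half-plane, uniformly for $0<\varepsilon\le1$. By part (a) and Lemma 4, its norm is at most $C|z|^Ne^{-T'\tau}$, uniformly along the sequence.

At a fixed real $\tau$, solutions of the Dirichlet problem converge in $H^1(\Omega)$ to the free ones as $\varepsilon\to0$. Hence

$$
\Big|\int_\Omega\dot\gamma(\tau)\nabla v_1\cdot\nabla v_2\Big|\le C\tau^Ne^{-T'\tau}\|v_1\|_{H^1(\Omega)}\|v_2\|_{H^1(\Omega)}\qquad\text{whenever }\Delta v_j=\tau^2v_j .
$$

Fix $\xi,\theta\in\mathbb R^n$ with $\frac12<|\theta|^2<1$. For large $\tau$ there are real vectors $\zeta_1,\zeta_2$ of length $\tau$ with sum $2\tau\theta+\xi$. They satisfy $\zeta_1\cdot\zeta_2\sim(2|\theta|^2-1)\tau^2$. Taking $v_j=e^{\zeta_j\cdot x}$ gives

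$$
\operatorname{ord}\int_\Omega\dot\gamma(z,x)e^{2z(\theta\cdot x-R_0)}e^{\xi\cdot x}\,dx\ge T' .
$$

The function $\dot\gamma\,e^{2z(\theta\cdot x-R_0)}$ is bounded on $\Pi\times\Omega$, and the exponentials $e^{\xi\cdot x}$ span a dense subspace of $L^1(\Omega)$. Lemma 4(b) therefore gives

$$
\operatorname{ord}\dot\gamma(\cdot,x)\ge T'-2R_0+2\theta\cdot x,\qquad x\in\Omega .
$$

Taking the supremum over $\theta$, we get $\operatorname{ord}\dot\gamma(\cdot,x)\ge T'-2(R_0-|x|)>0$. Letting $\tau\to\infty$ gives $\sigma_1=\sigma_2$. Lemma 4(c) then gives the assertion about the kernels. ∎
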